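\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dd}{\mathbb{D}_\diamondsuit}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mon}{Mon}

\title{Domino shuffling converges almost surely\\ to the Gaussian Free Field}
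\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Domino shuffling couples the uniform dimer covers of Aztec diamonds of all sizes. We prove that, under this coupling, the rescaled height fluctuations converge almost surely, and at a polynomial rate in~$L^2$, to a single sample of the Gaussian Free Field. This confirms, for domino shuffling and in the sense of distributions, the space-time picture conjectured by Borodin and Ferrari. We also compute the influence of the coin tosses on the limiting field, using a discrete wave equation with martingale noise that the height function satisfies.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the joint behavior of the homogeneous dimer model on Aztec diamonds of \emph{different} sizes. The Aztec diamond~$A_n$ is the subgraph of the grid~$(\Z+\frac12)^2$ spanned by the vertices of~$\ell^1$-norm at most~$n$. Let~$M_n$ be a uniform perfect matching of~$A_n$, and let~$h_n$ be its centered height function with unit jumps; see Section~\ref{sub:shuffling}. The matching is asymptotically frozen outside the arctic circle~\cite{JPS}, so we look at~$h_n$ in the liquid region:
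\[
\Dd:=\{v\in\R^2:|v|^2<\tfrac12\},\qquad \langle h_n,f\rangle:=n^{-2}\sum_{x\in\Z^2}f(x/n)h_n(x),\quad f\in C_c^\infty(\Dd).
\]
The asymptotic law of~$h_n$ is well understood. Let~$v=re^{i\phi}\mapsto\zeta=\rho e^{i\phi}$ be the map from~$\Dd$ to the unit disc given by~$r=\sqrt2\rho/(1+\rho^2)$. By~\cite{BG,CJY}, the variables~$\langle h_n,f\rangle$ converge in law to those of the \emph{Gaussian Free Field} (GFF) in the coordinate~$\zeta$, that is, of the centered Gaussian field with covariance
\begin{equation}\label{eq:GFF}
\mathcal G(v,v')\ :=\ \frac1{2\pi^2}\log\biggl|\frac{1-\zeta(v)\overline{\zeta(v')}}{\zeta(v)-\zeta(v')}\biggr|\,.
\end{equation}
See~\cite{Huang} for recent progress on this question in other domains.

Chelkak and Ramassamy~\cite{CR} explained the map~$\zeta$ geometrically, within the theory of t-embeddings~\cite{CLR2,CLR1}; their program was completed in~\cite{BNR}. They grow the diamond by urban renewals and find that its t-embedding evolves by a \emph{discrete wave equation}. For large~$n$ the solution becomes self-similar, i.e., a function of~$x/n$, and self-similar solutions of the wave equation are harmonic in~$\zeta$. Thus the conformal structure of the fluctuations is produced by the growth of the diamond.

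The same recursion has a random version, the \emph{domino shuffling}~\cite{EKLP,Propp}. It builds~$M_{n+1}$ from~$M_n$ and about~$n$ or more fresh coin tosses, and so places all the~$M_n$ on one probability space. Our main result is that the \emph{random} height function becomes self-similar too.

\begin{theorem}\label{thm:main}
On the probability space of the domino shuffling there is a random distribution~$\Gamma$ on~$\Dd$ such that, almost surely,
\[
\langle h_n,f\rangle\ \to\ \Gamma(f)\quad\text{as $n\to\infty$, for all~$f\in C_c^\infty(\Dd)$.}
\]
The field~$\Gamma$ is the GFF with covariance~\eqref{eq:GFF}. Moreover, there is an absolute constant~$\delta>0$ such that, for every compact~$\mathcal K\subset\Dd$ and all~$f$ supported in~$\mathcal K$,
\[
\|\langle h_n,f\rangle-\Gamma(f)\|_{L^2}\ \le\ C_{\mathcal K}\,\|f\|_{C^3}\,n^{-\delta}.
\]
\end{theorem}

In particular, $(\langle h_{n_1},f_1\rangle,\dots,\langle h_{n_k},f_k\rangle)\to(\Gamma(f_1),\dots,\Gamma(f_k))$ as~$\min n_j\to\infty$, with no relation required between the sizes or between the test functions. One large diamond predicts the macroscopic fluctuations of all later ones, and the tail~$\sigma$-field of the shuffling contains a whole GFF.

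Domino shuffling belongs to a family of~$(2+1)$-dimensional growth models in the anisotropic KPZ class~\cite{BF,Nordenstam}. For the continuous-time member of this family, Borodin and Ferrari proved that the heights at mutually \emph{space-like} points are described by a single GFF, pulled back to space-time by a map that is constant along rays. They conjectured that the space-like restriction can be dropped~\cite[Conjecture~1.4]{BF}. Theorem~\ref{thm:main} proves this picture for the shuffling, in a strong form.

The restriction is a real obstacle. Determinantal formulas are available only along space-like paths, and two points of the same ray are not space-like. Nor do these formulas determine the answer. The eigenvalues of the corners of a Hermitian Brownian motion have the same structure along space-like paths~\cite{FF}, yet the traces of the corner of size~$n$ at time~$t$ and of the corner of size~$2n$ at time~$2t$ have correlation~$\frac12$ rather than~$1$. The closest earlier results we know are the computation of space-time covariances in a Gaussian degeneration of the model~\cite{BCF}, logarithmic variance bounds in the stationary regime~\cite{CT,Toninelli}, and the hydrodynamic limit~\cite{Zhang}.

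Our second result describes how~$\Gamma$ depends on the coins. Let~$\xi_n(x):=\frac12$ (resp.,~$-\frac12$) if a vertical (resp., horizontal) pair of dimers is created at the face~$x$ at step~$n$, and~$\xi_n(x):=0$ if nothing is created there.

\begin{theorem}\label{thm:coins}
Let~$f\in C_c^\infty(\Dd)$, and let~$\psi$ be a smooth function with compact support in the cone~$\{(x,\tau):\tau>0,\ x/\tau\in\Dd\}$. Then
\[
\lim_{N\to\infty}\frac2N\sum_{n,x}\psi\Bigl(\frac xN,\frac nN\Bigr)\E\bigl[\Gamma(f)\xi_n(x)\bigr]\ =\ \iint\psi(x,\tau)f(x/\tau)\,\frac{\sqrt{1-2|x/\tau|^2}}{2\pi\tau^2}\,dx\,d\tau .
\]
If~$f\ne0$, then~$\liminf_{N\to\infty}N^{1/2}\|\Gamma(f)-\E[\Gamma(f)\,|\,M_N]\|_{L^2}>0$. In particular,~$\delta\le\frac12$.
\end{theorem}

On average, a coin tossed at time~$n$ thus has an effect of order~$n^{-2}$ on the limit, and this effect is located on the ray through the coin.

The proof of Theorem~\ref{thm:main} goes as follows. The increment of~$\langle h_n,f\rangle$ in one step is a linear statistic of the dimers, of size~$O(n^{-1})$, so we have to find cancellations in time. We show that this statistic is almost orthogonal to everything that can be seen from outside a collection of mesoscopic boxes. It can therefore be written, up to a small error, as a sum of local flips, and every flip is either a forward or a backward martingale increment for the shuffling. This is a quantitative Boltzmann--Gibbs principle in the spirit of Brox and Rost~\cite{BR}, and the use of two martingales goes back to Lyons and Zheng~\cite{LZ}. The main difficulty is to control the inverse Kasteleyn matrix of a box with a \emph{random} boundary, for which there is no formula. We do this by bounding its expected absolute value by a monomer correlation in the whole diamond.

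\begin{remark}\label{rem:missing}
We do \emph{not} treat the continuous-time model of~\cite{BF}, nor the moments of heights at individual points, in terms of which the conjecture was originally phrased. The exponent~$\delta$ that we obtain is small. We expect the true rate to be~$n^{-1/2}$, possibly with logarithmic corrections as in~\cite{CET}.
\end{remark}

\begin{remark}
Besides the correctness of the shuffling and Kasteleyn theory, we use three published results: the convergence in law recalled above, the asymptotics of the translation invariant coupling function~\cite{KOS}, and a polynomial bound on the spectral gap of the flip dynamics~\cite{LRS,RT}. The last two are stated in Section~\ref{sec:flips}.
\end{remark}

Throughout,~$\|\cdot\|_k$ is the~$L^k$ norm of a random variable and~$n$ is large. We fix a compact set~$\mathcal K\subset\Dd$ and a compact neighborhood~$\mathcal K'\subset\Dd$ of it. A face~$x$ with~$x/n\in\mathcal K'$, as well as its vertices, is said to be \emph{in the bulk}. The constants~$c,C$ and those implicit in~$\lesssim$ and~$O(\cdot)$ may depend on~$\mathcal K$ and~$\mathcal K'$; the exponents~$\delta,\delta_0,\delta_1$ do not.

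\section{Domino shuffling and the discrete wave equation}\label{sec:discrete}

\subsection{The shuffling and the height function}\label{sub:shuffling}
We label the faces of the grid by their centers~$x\in\Z^2$. The \emph{cells} of~$A_n$ are the faces in
\[
\cC_n:=\{x\in\Z^2:\ |x_1|+|x_2|<n,\ \ x_1+x_2+n\ \text{is odd}\}.
\]
Each edge of~$A_n$ is a side of exactly one cell. The set of inner faces of~$A_n$ is~$\cC_n\cup\cC_{n-1}$, and~$\cC_{n-1}\subset\cC_{n+1}$. We call the sides of a face~$E,N,W,S$ and write~$\nu_e$ for the outer unit normal of the side~$e$. We set~$\varepsilon_e:=1$ for vertical edges and~$\varepsilon_e:=-1$ for horizontal ones.

The shuffling starts from~$M_0=\varnothing$. To obtain~$M_{n+1}$, one acts in every cell~$x\in\cC_{n+1}$ as follows:
\begin{itemize}
\item if two sides of~$x$ belong to~$M_n$, both are removed;
\item if one side belongs to~$M_n$, it is replaced by the opposite side;
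\item if no side belongs to~$M_n$, the pair~$\{E,W\}$ or the pair~$\{N,S\}$ is created, according to an independent fair coin.
\end{itemize}
Each~$M_n$ is a uniform perfect matching of~$A_n$; see~\cite{EKLP,Propp}.

Write~$\eta_n(e):=\one[e\in M_n]-\mathbb P[e\in M_n]$. The centered height function~$h_n:\Z^2\to\R$ vanishes outside~$\cC_n\cup\cC_{n-1}$ and satisfies
\begin{equation}\label{eq:height}
h_n(x)-h_n(x+\nu_e)=\varepsilon_e\eta_n(e)\quad\text{for each side~$e$ of a cell~$x\in\cC_n$.}
\end{equation}
It is well defined because~$\eta_n$ sums to zero around every vertex. For~$x_1+x_2+n$ odd we set~$H(x,n):=h_n(x)$.

For~$x\in\cC_{n+1}$, let~$\widehat\xi_n(x):=-\frac12$ (resp.,~$\frac12$) if a vertical (resp., horizontal) pair of~$M_n$ is removed at~$x$, and~$\widehat\xi_n(x):=0$ otherwise.

\begin{proposition}\label{prop:wave}
We have~$h_{n+1}=h_n$ on~$\cC_n$. Moreover, for all~$x\in\cC_{n+1}$,
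\begin{equation}\label{eq:wave}
H(x,n+1)+H(x,n-1)-\tfrac12\sum_{y\sim x}H(y,n)\ =\ \xi_{n+1}(x)+\widehat\xi_n(x).
\end{equation}
\end{proposition}

\begin{proof}
Let~$e$ be a side of~$x\in\cC_{n+1}$ and~$y:=x+\nu_e$. By~\eqref{eq:height},
\begin{equation}\label{eq:two}
h_{n+1}(x)-h_{n+1}(y)=\varepsilon_e\eta_{n+1}(e),\qquad h_n(y)-h_n(x)=\varepsilon_e\eta_n(e);
\end{equation}
if~$y\notin\cC_n$, all terms of the second identity vanish. In each of the three cases of the shuffling, the number~$\one[e\in M_n]+\one[e\in M_{n+1}]$ is the same for opposite sides of~$x$, and its values on adjacent sides add up to~$1$. Hence~$\varepsilon_e(\eta_n(e)+\eta_{n+1}(e))$ does not depend on~$e$. Adding the identities~\eqref{eq:two}, we see that~$h_{n+1}-h_n$ takes the same value at the four neighbors of~$x$. It vanishes when~$|y_1|+|y_2|=n+1$, and therefore on all of~$\cC_n$.

Now subtract the identities~\eqref{eq:two} and average over~$e$. The left-hand side of~\eqref{eq:wave} equals~$\frac14\sum_e\varepsilon_e(\eta_{n+1}(e)-\eta_n(e))$. Without centering, this expression is~$\xi_{n+1}(x)+\widehat\xi_n(x)$. Both terms have mean zero, since~$M_n$ and~$M_{n+1}$ are uniform.
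\end{proof}

The left-hand side of~\eqref{eq:wave} is the wave operator that governs the t-embeddings in~\cite{CR}. For edge probabilities, this operator already appears in~\cite{CEP}.

\subsection{Flips as martingale increments}
For an inner face~$x$ of~$A_n$, let~$M^x$ be the matching~$M$ with the two dimers at~$x$ rotated if~$M$ contains two sides of~$x$, and let~$M^x:=M$ otherwise. For a function~$u$ of the matching, set~$(\Pi_xu)(M):=\frac12(u(M)+u(M^x))$.

\begin{proposition}\label{prop:mart}
Let~$u$ be a function on the perfect matchings of~$A_n$. The random variable~$(u-\Pi_xu)(M_n)$ has zero conditional mean
\begin{enumerate}
\item given~$M_0,\dots,M_{n-1}$, if~$x\in\cC_n$;
\item given~$M_{n+1},M_{n+2},\dots$, if~$x\in\cC_{n-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases we check that the conditional law of~$M_n$ is invariant under~$M\mapsto M^x$. If~$x\in\cC_n$, then~$M_n$ contains two sides of~$x$ exactly when they were created at step~$n$, and the flip changes the outcome of one fair coin. If~$x\in\cC_{n-1}\subset\cC_{n+1}$, a pair of dimers at~$x$ is removed at the next step whatever its orientation. Thus~$M$ and~$M^x$ have the same transition probabilities, and they are equally likely. We conclude by Bayes' formula and the Markov property.
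\end{proof}

The two noises in~\eqref{eq:wave} are of this form:~$\xi_{n+1}(x)=(1-\Pi_x)h_{n+1}(x)$ and~$\widehat\xi_n(x)=(1-\Pi_x)h_n(x)$.

\subsection{The increment of the height along rays}
For~$v\in\R^2$ and a side~$e$, let
\begin{equation}\label{eq:c}
c_e(v):=\tfrac14\,\varepsilon_e\,(1-2v\cdot\nu_e).
\end{equation}
For a function~$\varphi$ on~$\cC_n$ and a test function~$f$, define
\[
J_n(\varphi):=\sum_{x\in\cC_n}\varphi(x)\sum_{e\text{ side of }x}c_e(x/n)\,\eta_n(e),\qquad X_n(f):=\frac2{n^2}\sum_{x\in\cC_n}f(x/n)H(x,n).
\]
We will use the crude bound~$\|h_n(x)\|_2\lesssim\sqrt n$ for~$x$ in the bulk, which is proved in Section~\ref{sub:poly}.

\begin{proposition}\label{prop:increment}
If~$f$ is supported in~$\mathcal K$ and~$\|f\|_{C^2}\le1$, then
\[
\bigl\|X_n(f)-X_{n-1}(f)-2n^{-2}J_n(f(\cdot/n))\bigr\|_2\ \lesssim\ n^{-3/2}.
\]
\end{proposition}

\begin{proof}
Let~$F(x,\tau):=2\tau^{-2}f(x/\tau)$ and~$\pi_e(x):=\varepsilon_ec_e(x/n)$. Then
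\[
\textstyle\partial_\tau F+\operatorname{div}(Fx/\tau)=0,\qquad\sum_e\pi_e=1,\qquad\sum_e\pi_e\nu_e=-x/n.
\]
By~\eqref{eq:height},
\[
2n^{-2}J_n(f(\cdot/n))\ =\ X_n(f)-\sum_{y\in\cC_{n-1}}h_n(y)\sum_eF(y-\nu_e,n)\,\pi_e(y-\nu_e).
\]
By Taylor's formula, the inner sum equals~$(F+\operatorname{div}(Fx/\tau))(y,n)+O(n^{-4})=F(y,n-1)+O(n^{-4})$. Since~$h_n=h_{n-1}$ on~$\cC_{n-1}$, the main term is~$X_{n-1}(f)$. The error involves~$O(n^2)$ faces in the bulk, so its norm is~$O(n^{-4}\cdot n^2\cdot\sqrt n)$.
\end{proof}

The next two sections concern a single uniform matching of~$A_n$. Their goal is Proposition~\ref{prop:decomp}, which writes~$J_n$ as a sum of flips.

\section{The Kasteleyn operator of the Aztec diamond}\label{sec:kasteleyn}

\subsection{A gauge given by homogeneous polynomials}\label{sub:poly}
The computation in this subsection is a version of the description of the Aztec diamond by Krawtchouk polynomials~\cite{Joh02,Joh05}. Rotate the picture by~$45^\circ$ and index the cell~$x=nv$ by
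\[
i:=\tfrac12(x_1-x_2+n+1),\quad j:=\tfrac12(x_1+x_2+n+1),\qquad s:=\tfrac{i-1/2}n,\quad t:=\tfrac{j-1/2}n.
\]
Then~$1\le i,j\le n$, $2s=1+v_1-v_2$ and~$2t=1+v_1+v_2$. The liquid region becomes~$(s-\frac12)^2<t(1-t)$. The white vertices form columns~$W_0,\dots,W_n$, each numbered from~$1$ to~$n$. The black vertices form columns~$B_1,\dots,B_n$, each numbered from~$0$ to~$n$. The sides~$N$ and~$W$ of the cell~$(i,j)$ join the~$j$-th vertex of~$W_{i-1}$ to the vertices~$j$ and~$j-1$ of~$B_i$, respectively. The sides~$E$ and~$S$ do the same for the~$j$-th vertex of~$W_i$.

Let~$\cP_k$ be the space of real homogeneous polynomials of degree~$k$ in~$\alpha,\beta$, with orthonormal basis~$\alpha^r\beta^{k-r}/\sqrt{r!(k-r)!}$. Multiplication by~$\alpha$ has norm at most~$\sqrt{k+1}$, and its adjoint is~$\partial_\alpha$. The scalar product is invariant under orthogonal changes of variables. Hence, with~$p:=(\alpha+\beta)/\sqrt2$ and~$q:=(\alpha-\beta)/\sqrt2$, the vectors
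\[
\ket m:=p^mq^{k-m}/\sqrt{m!(k-m)!},\qquad 0\le m\le k,
\]
form another orthonormal basis. They are the eigenvectors of~$\cN:=p\,\partial_p=\frac12(k+\alpha\partial_\beta+\beta\partial_\alpha)$, with eigenvalues~$m$.

Identify~$\R^{W_i}$ with~$\cP_{n-1}$ (the vertex~$j$ corresponds to~$r=j-1$) and~$\R^{B_i}$ with~$\cP_n$ (where~$r=j$). For a function~$g=(g_0,\dots,g_n)$ on white vertices, set
\begin{equation}\label{eq:K}
(Kg)_i\ :=\ \frac{p\,g_{i-1}}{\sqrt{i-1/2}}+\frac{q\,g_i}{\sqrt{n-i+1/2}}\,,\qquad 1\le i\le n.
\end{equation}
The entries of~$\sqrt2K$ on the sides~$N,W,E,S$ of the cell~$(i,j)$ are
\begin{equation}\label{eq:weights}
\sqrt{\tfrac j{i-1/2}}\,,\quad\sqrt{\tfrac{n+1-j}{i-1/2}}\,,\quad\sqrt{\tfrac j{n-i+1/2}}\,,\quad-\sqrt{\tfrac{n+1-j}{n-i+1/2}}\,.
\end{equation}
Their alternating product around each inner face is~$-1$, so~$K$ is a Kasteleyn matrix for the uniform model. By~\cite{Kenyon}, for distinct edges~$e=bw$ and~$e'=b'w'$,
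\begin{equation}\label{eq:cov}
\E[\eta_n(e)\eta_n(e')]=-K(b,w)K^{-1}(w,b')K(b',w')K^{-1}(w',b).
\end{equation}

In the basis~$\ket m$, the operator~\eqref{eq:K} reads
\[
(Kg)_i[m]=\lambda_i(m)\,g_{i-1}[m-1]+\rho_i(m)\,g_i[m],\qquad\lambda_i(m):=\sqrt{\tfrac m{i-1/2}}\,,\quad\rho_i(m):=\sqrt{\tfrac{n-m}{n-i+1/2}}\,.
\]
Note that~$\lambda_i(m)<1<\rho_i(m)$ for~$m<i$, while~$\rho_i(m)<1<\lambda_i(m)$ for~$m\ge i$. Let~$G_{i,i'}:\R^{B_{i'}}\to\R^{W_i}$ denote the blocks of~$K^{-1}$.

\begin{proposition}\label{prop:inverse}
The vector~$G_{i,i'}\ket m$ vanishes unless~$m<i'\le i$ or~$i<i'\le m$. In these cases it is a multiple of~$\ket{m+i-i'}$, and
\[
\|G_{i,i'}\ket m\|\ \le\ \exp\bigl(-\tfrac1{2n}\,|m-i'+\tfrac12|\cdot(|i-i'|-1)_+\bigr).
\]
Moreover,~$|\det K|=\prod_{i=1}^n\prod_{m=0}^n\max\{\lambda_i(m),\rho_i(m)\}$.
\end{proposition}

\begin{proof}
The equations decouple along the diagonals~$i-m=\mathrm{const}$. Since~$\lambda_i(0)=\rho_i(n)=0$, each diagonal carries a square triangular system. Its pivots are the~$\rho$'s if~$i-m\ge1$ and the~$\lambda$'s if~$i-m\le0$, which gives the determinant. In the first case, the solution with a unit source at~$(i',m)$ vanishes to the left of the column~$i'$, equals~$1/\rho_{i'}(m)$ in this column, and gets multiplied by~$-\lambda/\rho$ at each step to the right. In the second case it starts with~$1/\lambda_{i'}(m)$ in the column~$i'-1$ and gets multiplied by~$-\rho/\lambda$ at each step to the left. Finally,~$\min\{\lambda_i(m),\rho_i(m)\}^2\le1-|m-i+\frac12|/n$.
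\end{proof}

In particular, all blocks of~$K^{-1}$ have norm at most~$1$. In a column of cells that meets the bulk, the weights~\eqref{eq:weights} are bounded. So~\eqref{eq:cov} shows that
\begin{equation}\label{eq:column}
\textstyle\Var\sum_ea_e\eta_n(e)\lesssim n\quad\text{if~$|a_e|\le1$ and the edges~$e$ belong to one such column.}
\end{equation}
The height~$h_n(x)$ is a sum of this kind, as one sees by walking from the outer face along a column. This is the bound used in Proposition~\ref{prop:increment}.

\subsection{Local estimates}
On the column~$W_i$, let~$\cJ:=(\cN-i+\frac12)/n$ and let~$P_i:=\one[\cJ<0]$ be the projection onto the span of~$\ket0,\dots,\ket{i-1}$.

\begin{proposition}\label{prop:local}
There are~$\delta_0,\delta_1\in(0,\frac13)$ such that the following holds for each~$w\in W_i$ in the bulk and~$2\le L\le n^{\delta_0}$.
\begin{enumerate}
\item If~$|i-i'|\le L$, then~$\sum_{b\in B_{i'}}|K^{-1}(w,b)|^2\lesssim(1+|i-i'|)^{-1}$.
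\item The sum of~$|K^{-1}(w,b)|^2$ over~$b\in B_i\cup B_{i+1}$ with~$|b-w|>L$ is~$O(L^{-1/2})$.
\item If~$I\ni w$ is an interval of~$L$ vertices of~$W_i$, then~$\sum_{u\in I,\,u'\notin I}P_i(u,u')^2\ge\delta_1\log L-C$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the basis of vertices,~$\cJ$ is a Jacobi matrix of norm at most~$1$, with diagonal entries~$\frac12-\frac in$ and off-diagonal entries~$\sqrt{j(n-j)}/(2n)$. Let~$\cJ_0$ be the Jacobi matrix on~$\Z$ with these entries frozen at~$w$. Up to~$O(1/n)$, its symbol is~$\frac12-s+\sqrt{t(1-t)}\cos\theta$. As~$w$ is in the bulk, the symbol has two simple zeros~$\pm\theta_0$, with~$\theta_0$ bounded away from~$0$ and~$\pi$. We claim that for every interval~$U\subset\R$ and all~$u,u'$ within distance~$2n^{\delta_0}$ of~$w$,
\begin{equation}\label{eq:locallaw}
\one_U(\cJ)(u,u')=\one_U(\cJ_0)(u,u')+O(n^{-2\delta_0}).
\end{equation}

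Let~$D:=\lceil n^{8\delta_0}\rceil$. For a polynomial of degree~$D$, the entry~$(u,u')$ only depends on a window of size~$O(D)$, in which~$\cJ-\cJ_0=O(D/n)$. If the polynomial is bounded on~$[-1,1]$, an expansion in Chebyshev polynomials shows that the two entries differ by~$O(D^4/n)$. By Jackson's theorem, the same holds with error~$O(D^{-1/2}+D^4/n)$ for bounded functions with Lipschitz constant~$O(D^{1/2})$. Now~$\one_U$ differs from such a function by at most the sum of two Lipschitz bumps of width~$D^{-1/2}$. The diagonal entries of these bumps are~$O(D^{-1/4})$ for~$\cJ_0$, and hence for~$\cJ$ if~$\delta_0$ is small. By the Cauchy--Schwarz inequality, this proves~\eqref{eq:locallaw}.

It follows that the spectral measure~$\mu_w$ of~$\cJ$ at~$w$ satisfies~$\mu_w([-y,y])\lesssim y+n^{-2\delta_0}$. By Proposition~\ref{prop:inverse}, the sum in~(1) is at most~$\int\exp(-|y|(|i-i'|-1)_+)\,d\mu_w(y)$, which gives~(1).

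Next,~$G_{i,i}=\gamma(\cJ)\,\partial_q/\sqrt n$ and~$G_{i,i+1}=\gamma'(\cJ)\,\partial_p/\sqrt n$, where~$\gamma,\gamma'$ are bounded and are Lipschitz on either side of~$0$. The operators~$\partial_q/\sqrt n$ and~$\partial_p/\sqrt n$ are bounded and only connect neighboring vertices. By Jackson's theorem, there are bounded polynomials of degree at most~$L/4$ that are within~$O(L^{-1/2})$ of~$\gamma,\gamma'$ outside~$[-L^{-1/2},L^{-1/2}]$. They do not contribute to the sum in~(2), and the squared~$L^2(\mu_w)$ norm of the remainders is~$O(L^{-1/2})$.

Finally,~\eqref{eq:locallaw} gives~$|P_i(u,u')|=|\sin\theta_0(u-u')|/(\pi|u-u'|)+O(L^{-2})$ for~$u\in I$ and~$0<|u-u'|\le L$. Summing the squares yields~(3).
\end{proof}

\subsection{Monomer correlations}
For a subgraph~$\mathsf G\subset A_n$, let~$Z(\mathsf G)$ be its dimer partition function with the weights~$|K|$. Set
\[
\Mon(w,b):=Z(A_n\smallsetminus\{w,b\})/Z(A_n).
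\]

\begin{proposition}\label{prop:monomer}
Let~$I$ be an interval of~$L\le n^{\delta_0}$ vertices of a white column, lying in the bulk. Then~$\sum_{w\in I}\Mon(w,b)\lesssim L^{1-\delta_1}$ for every black vertex~$b$.
\end{proposition}

\begin{proof}
Order the columns as~$W_0,B_1,W_1,\dots,B_n,W_n$. The \emph{state} of a column is the set of its vertices that are matched to the left. Let~$T_r(S',S)$ be the weight of the matchings between the complement of~$S$ in the~$r$-th column and the set~$S'$ in the next one. Then~$Z(A_n)$ is the entry of~$T_{2n-1}\cdots T_0$ between the empty and the full state.

The edges between two consecutive columns form a path, so~$T_r(S',S)$ is a minor of the corresponding bidiagonal block of~$|K|$. Up to the complementation of~$S$, the operator~$T_r$ is thus the direct sum of all exterior powers of this block. The block of~$|K|$ is obtained from the block of~$K$ by changing the signs of some rows and columns. Its singular values are therefore the~$\lambda_i(m)$ or the~$\rho_i(m)$, and~$\|T_r\|$ is the product of those that exceed~$1$. By Proposition~\ref{prop:inverse},
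\[
\textstyle Z(A_n)=|\det K|=\prod_r\|T_r\|.
\]

Replace each~$T_r$ by the contraction~$T_r/\|T_r\|$. Propagate the empty state from the left and the full state from the right, up to a given column. The two resulting vectors have norm at most~$1$ and scalar product~$1$. Hence they are the same unit vector, which we call~$\Omega$, and it is a top singular vector of the preceding~$T_r$. No singular value of a block equals~$1$, so this vector is unique up to sign. In the column~$W_i$ it is the Slater determinant associated with the projection~$P_i$, up to changing the signs of some vertices.

Removing a vertex~$u$ amounts to inserting the contraction~$\sigma_u$ that sends a state~$S\not\ni u$ to~$S\cup\{u\}$ and kills the other states. Therefore,~$\sum_{w\in I}\Mon(w,b)$ is at most~$\|\sum_{w\in I}\sigma_w\Omega\|$ if~$b$ is to the right of~$I$, and at most~$\|\sum_{w\in I}\sigma_w^*\Omega\|$ otherwise. In both cases,
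\begin{equation}\label{eq:mon2}
\Bigl(\sum_{w\in I}\Mon(w,b)\Bigr)^2\ \le\ L+2\sum_{w<w'}\langle\sigma_w\Omega,\sigma_{w'}\Omega\rangle.
\end{equation}

The last scalar product is the density matrix of hard-core bosons, which we evaluate as in Lenard's work~\cite{Lenard}. By the Jordan--Wigner transformation and Wick's formula, it equals~$\pm\frac12$ times the minor of~$1-2P_i$ with rows~$(w,w']$ and columns~$[w,w')$. Let~$\varkappa_l\in[0,1]$ be the eigenvalues of the restriction of~$P_i$ to~$[w,w']$. A minor of corank one is bounded by the product of all singular values but the smallest, and~$|1-2\varkappa|\le e^{-2\varkappa(1-\varkappa)}$. So the minor is~$O(\exp(-2\sum_l\varkappa_l(1-\varkappa_l)))$. The sum in the exponent is the one in Proposition~\ref{prop:local}(3). Hence~$\langle\sigma_w\Omega,\sigma_{w'}\Omega\rangle\lesssim|w-w'|^{-2\delta_1}$, and the claim follows from~\eqref{eq:mon2}.
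\end{proof}

\section{The increment along rays as a sum of flips}\label{sec:flips}

The coefficients~\eqref{eq:c} were dictated by the geometry of rays. They also fit the Kasteleyn operator, through the following identity: for commuting variables~$A$ and~$B$,
\begin{equation}\label{eq:key}
(c_EA-c_SB)(A+B)-(c_NA+c_WB)(A-B)\ =\ (1-t)A^2+(1-2s)AB+tB^2.
\end{equation}
Indeed,~$c_E-c_N=1-t$, $c_W-c_S=t$ and~$c_E-c_S+c_N-c_W=v_2-v_1=1-2s$.

We call a function~$\varphi$ on~$\cC_n$ \emph{$L$-regular} if it is supported in the bulk,~$|\varphi|\le C$, and its values at neighboring cells differ by at most~$C/L$. We write~$J=J_n$, and~$J^i(\varphi)$ for the contribution of the~$i$-th column of cells to~$J(\varphi)$.

\subsection{Decorrelation between columns}

\begin{proposition}\label{prop:columns}
If~$\varphi$ is~$L$-regular and~$1\le L\le n$, then
\[
\sum_{i\ne i'}\bigl|\Cov(J^i(\varphi),J^{i'}(\varphi))\bigr|\ \lesssim\ n^2L^{-2}\log n.
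\]
\end{proposition}

\begin{proof}
Only the columns that meet the bulk matter. Let~$\sA_i:\R^{W_{i-1}}\oplus\R^{W_i}\to\R^{B_i}$ be the part of~$K$ in the~$i$-th column of cells, with the entry of each edge~$e$ multiplied by~$\varphi c_e$. For~$1\le m\le n-1$, take~$g:=\ket{m-1}\in\cP_{n-2}$ and set
\[
\mathbf e_i(m):=n^{-1}\bigl(-\sqrt{i-\tfrac12}\;qg\,,\ \sqrt{n-i+\tfrac12}\;pg\bigr).
\]
This vector has norm at least~$c$. It spans the pairs of multiples of~$\ket{m-1}$ and~$\ket m$ on which~\eqref{eq:K} vanishes. Put~$a_i(k,m):=\langle k|\sA_i\mathbf e_i(m)\rangle$.

Let~$i'=i+r>i$. By~\eqref{eq:cov}, the covariance equals~$-\tr(\sA_iK^{-1}\sA_{i'}K^{-1})$. We expand it using Proposition~\ref{prop:inverse}. For a source~$\ket k$ in~$B_i$, the restriction of~$K^{-1}\ket k$ to~$W_{i'-1}\cup W_{i'}$ is a multiple of~$\mathbf e_{i'}(k+r)$, and it vanishes unless~$k<i$. For a source~$\ket{m+r}$ in~$B_{i'}$, the restriction to~$W_{i-1}\cup W_i$ is a multiple of~$\mathbf e_i(m)$, and it vanishes unless~$m\ge i$. Hence
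\[
|\Cov(J^i,J^{i+r})|\ \lesssim\sum_{k<i\le m\le n-r}e^{-(m-k)r/(2n)}\,|a_i(k,m)|\,|a_{i+r}(m+r,k+r)|.
\]
Bound the product by the sum of squares and sum over~$r$. We get
\begin{equation}\label{eq:sumcov}
\sum_{i\ne i'}|\Cov(J^i,J^{i'})|\ \lesssim\ \sum_i\sum_{k,m}\frac n{|m-i+\frac12|}\,|a_i(k,m)|^2,
\end{equation}
where~$k$ and~$m$ lie on opposite sides of~$i-\frac12$.

We now estimate~$a_i$. Viewing~$\varphi$ and the~$c_e$ as diagonal operators in the basis of vertices, we have
\[
\sA_i\mathbf e_i(m)=\tfrac1{2n}\bigl[(\alpha c_E-\beta c_S)\varphi\,(\alpha+\beta)-(\alpha c_N+\beta c_W)\varphi\,(\alpha-\beta)\bigr]g.
\]
Moving the diagonal operators to the left changes the operator acting on~$g$ by~$O(1/L)$ in norm. We then apply~\eqref{eq:key} and replace~$t$ and~$1-t$ by~$\alpha\partial_\alpha/n$ and~$\beta\partial_\beta/n$, at the cost~$O(1/n)$. Since
\[
\beta\partial_\beta\,\alpha^2+\alpha\partial_\alpha\,\beta^2=\alpha\beta\,(\alpha\partial_\beta+\beta\partial_\alpha),\qquad(\alpha\partial_\beta+\beta\partial_\alpha)g=(2m-n)g,
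\]
we obtain
\[
\sA_i\mathbf e_i(m)\ =\ \frac{m-i+\frac12}n\,Ug+\frac1L\,Vg,\qquad U:=\frac{\varphi\,\alpha\beta}n\,,
\]
where~$U,V:\cP_{n-2}\to\cP_n$ are bounded and do not depend on~$m$. In the basis of vertices,~$\cN$ is tridiagonal with entries~$O(n)$, so~$\|[\cN,\varphi]\|\lesssim n/L$. Also~$[\cN,\alpha\beta]=p^2$. Thus~$\|[\cN,U]\|\lesssim n/L$.

If~$k$ and~$m$ are on opposite sides of~$i-\frac12$, then~$|m-i+\frac12|\le|k-(m-1)|+1$. Moreover,~$(k-m+1)\langle k|Ug\rangle=\langle k|[\cN,U]g\rangle$. Therefore
\[
|a_i(k,m)|\ \le\ n^{-1}|\langle k|[\cN,U]g\rangle|+n^{-1}|\langle k|Ug\rangle|+L^{-1}|\langle k|Vg\rangle|,
\]
and the sum of the squares over these~$k$ is~$O(L^{-2})$. It remains to sum over~$m$ and~$i$ in~\eqref{eq:sumcov}.
\end{proof}

\subsection{Conditioning on the exterior of a box}
A \emph{box}~$\Lambda$ is a square of~$8L\times8L$ cells in the coordinates~$(i,j)$, lying in the bulk. Let~$\mathcal F_\Lambda$ be the~$\sigma$-field generated by the edges that are not sides of cells of~$\Lambda$. Given~$\mathcal F_\Lambda$, the rest of~$M_n$ is a uniform matching of a random graph~$\mathsf G_\Lambda$, obtained from the union of the cells of~$\Lambda$ by deleting some boundary vertices. The graph~$\mathsf G_\Lambda$ has no holes.

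\begin{proposition}\label{prop:box}
Let~$8L\le n^{\delta_0}$, and let~$\varphi$ be~$L$-regular and supported in the central~$2L\times2L$ square of a box~$\Lambda$. Then~$Y:=\E[J(\varphi)\,|\,\mathcal F_\Lambda]$ satisfies~$\|Y\|_2\lesssim L^{1-\delta_1/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1: freezing the coefficients.} Let~$(s,t)$ now denote the coordinates of the center of~$\Lambda$. We replace the~$c_e$ by their values at this point, which changes~$Y$ by~$O(L^3/n)=O(1)$. Let~$K_0$ be the translation invariant operator on the whole lattice with the entries
\[
\sqrt{t/2s}\,,\quad\sqrt{(1-t)/2s}\,,\quad\sqrt{t/(2-2s)}\,,\quad-\sqrt{(1-t)/(2-2s)}
\]
on the sides~$N,W,E,S$. In~$\Lambda$ it is gauge equivalent to~$K$, and the ratios of the entries are~$1+O(L/n)$. So the gauge functions can be chosen to be~$1+O(L^2/n)$.

Write~$A:=\sqrt t$ and~$B:=\sqrt{1-t}\,z_2$. The symbol of~$K_0$, and the symbol of the operator with entries~$c_eK_0(e)$, are
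\[
\mathsf P=\frac{z_1(A+B)}{\sqrt{2s}}+\frac{A-B}{\sqrt{2-2s}}\,,\qquad\mathsf Q=\frac{z_1(c_NA+c_WB)}{\sqrt{2s}}+\frac{c_EA-c_SB}{\sqrt{2-2s}}\,.
\]
On the unit torus,~$\mathsf P$ has exactly two zeros~$z$ and~$\overline z$. They are simple, and~$z_2=e^{i\theta}$ with~$2\sqrt{t(1-t)}\cos\theta=2s-1$. In particular~$|1-z_2^2|\ge c$. By~\eqref{eq:key}, at these zeros
\begin{equation}\label{eq:Qzero}
\sqrt{2-2s}\,(A+B)\,\mathsf Q\ =\ AB\bigl(2\sqrt{t(1-t)}\cos\theta+1-2s\bigr)\ =\ 0.
\end{equation}

Let~$K_0^{-1}$ be the inverse defined by the Fourier integral over the unit torus. We use the following standard asymptotics~\cite[Section~4]{KOS}, which is uniform over the bulk:
\begin{equation}\label{eq:K0}
K_0^{-1}(w,b)=\operatorname{Re}\bigl(z^{d}/\ell(d)\bigr)+O(|d|^{-2}).
\end{equation}
Here~$d\in\Z^2$ is the displacement between~$w$ and~$b$,~$z^d$ is the plane wave associated with the zero~$z$, and~$\ell$ is a complex-valued linear form with~$|\ell(d)|\asymp|d|$.

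\smallskip
\emph{Step 2: a Cauchy formula.} Let~$K_\Lambda^{-1}$ be the inverse of the restriction of~$K_0$ to~$\mathsf G_\Lambda$, and let~$R:=K_\Lambda^{-1}-K_0^{-1}$. Let~$\sA$ be the matrix with entries~$\varphi c_eK_0(e)$. The conditional probability of an edge~$bw$ is~$K_0(b,w)K_\Lambda^{-1}(w,b)$. Hence~$Y=\tr(\sA R)-\E\tr(\sA R)$.

Away from the boundary of~$\Lambda$ we have~$K_0R=0$ and~$RK_0=0$. Let~$\chi$ be a~$C/L$-Lipschitz function of the vertices, equal to~$1$ on the central square of side~$4L$ and supported in the one of side~$6L$. Then~$\chi R\chi=K_0^{-1}[K_0,\chi]\,R\,[\chi,K_0]K_0^{-1}$, and so
\begin{equation}\label{eq:cauchy}
\tr(\sA R)=\tr\bigl(R\,[\chi,K_0]\,K_0^{-1}\sA K_0^{-1}\,[K_0,\chi]\bigr).
\end{equation}
The commutators have entries~$O(1/L)$, located at distance at least~$cL$ from the support of~$\varphi$.

We claim that~$(K_0^{-1}\sA K_0^{-1})(w,b)=O(1/L)$ for~$w,b$ at such a distance. This entry is a sum over~$O(L^2)$ cells. Insert~\eqref{eq:K0} in both factors. The error terms, and the variation of~$1/\ell$ within a cell, contribute~$O(L^{-3})$ per cell. If the same zero is chosen in both factors, the phase does not depend on the cell, and the sum over the four sides is proportional to~$\mathsf Q(z)$ or~$\mathsf Q(\overline z)$. It vanishes by~\eqref{eq:Qzero}. If conjugate zeros are chosen, the summand is~$z_2^{\pm2j}$ times a function of the row~$j$ with increments~$O(L^{-3})$. Summation by parts in~$j$ gives~$O(L^{-3})$ per cell again. This proves the claim, and~\eqref{eq:cauchy} yields
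\begin{equation}\label{eq:trAR}
|\tr(\sA R)|\ \lesssim\ L^{-3}\sum_{w,b}|R(w,b)|,
\end{equation}
where~$w,b$ run over the central square of side~$7L$.

\smallskip
\emph{Step 3: the~$L^1$ bound.} By Cramer's rule and Step~1,
\[
|K_\Lambda^{-1}(w,b)|\ \lesssim\ Z(\mathsf G_\Lambda\smallsetminus\{w,b\})/Z(\mathsf G_\Lambda).
\]
A configuration outside~$\Lambda$ has probability equal to its weight times~$Z(\mathsf G_\Lambda)/Z(A_n)$. On taking the expectation the denominators cancel, and we get
\[
\E|K_\Lambda^{-1}(w,b)|\ \lesssim\ \Mon(w,b).
\]
By Proposition~\ref{prop:monomer} and~\eqref{eq:K0},~$\E\sum_{w,b}|R(w,b)|\lesssim L^{4-\delta_1}$. Thus~\eqref{eq:trAR} gives~$\|Y\|_1\lesssim L^{1-\delta_1}$.

\smallskip
\emph{Step 4: from~$L^1$ to~$L^2$.} Let~$G$ be the restriction of~$K^{-1}$ to the vertices of~$\Lambda$. Then~$\|G\|\lesssim L$ by Proposition~\ref{prop:inverse}, and~$\|G\|_{\mathrm{HS}}^2\lesssim L^2\log L$ by Proposition~\ref{prop:local}(1). Before centering, the Laplace transform of~$J(\varphi)$ is~$\det(1+(K_\vartheta-K)K^{-1})$, where~$K_\vartheta(e)=e^{\vartheta\varphi c_e}K(e)$. So its~$r$-th cumulant is a linear combination of traces of products of~$k\le r$ factors~$G$, separated by bounded operators supported on edges. Such a trace is~$O(L^2)$ for~$k=1$, and~$O(\|G\|^{k-2}\|G\|_{\mathrm{HS}}^2)$ for~$k\ge2$. Taking~$r=2$ and~$r=4$, we find~$\|Y\|_4\le\|J(\varphi)\|_4\lesssim L\log L$. Finally,~$\|Y\|_2\le\|Y\|_1^{1/3}\|Y\|_4^{2/3}$.
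\end{proof}

\subsection{The decomposition}
We use the following result of Randall and Tetali~\cite{RT}, which builds on~\cite{LRS}. \emph{For the uniform domino tilings of any simply connected region made of~$k$ squares, the operator~$\sum_x(1-\Pi_x)$ has spectral gap at least~$c\,k^{-C_0}$, where~$c$ and~$C_0$ are absolute constants.} It applies to each connected component of~$\mathsf G_\Lambda$, and hence to~$\mathsf G_\Lambda$.

\begin{proposition}\label{prop:decomp}
There is~$\delta\in(0,\frac14)$ with the following property. If~$f$ is supported in~$\mathcal K$ and~$\|f\|_{C^2}\le1$, then~$J_n(f(\cdot/n))=D_n+\widehat D_n+Y_n$, where
\[
D_n=\sum_{x\in\cC_n}(1-\Pi_x)u_x,\qquad\widehat D_n=\sum_{x\in\cC_{n-1}}(1-\Pi_x)u_x
\]
for some functions~$u_x$ of~$M_n$, and
\[
\|D_n\|_2+\|\widehat D_n\|_2\lesssim n^{5/4},\qquad\|Y_n\|_2\lesssim n^{1-\delta}.
\]
\end{proposition}

\begin{proof}
Let~$L$ be the integer part of a small power of~$n$, to be chosen below. Take the partition of unity~$(\chi_\Lambda)$ by products of tent functions centered on a grid of mesh~$L$ in the coordinates~$(i,j)$. Here~$\Lambda$ is the~$8L\times8L$ square with the same center as~$\chi_\Lambda$, and we keep only those~$\Lambda$ for which~$\chi_\Lambda f(\cdot/n)\ne0$. These boxes split into~$64$ classes, each consisting of boxes with no common cells. It suffices to decompose the contribution of one class,
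\[
F:=\sum_\Lambda F_\Lambda,\qquad F_\Lambda:=J(\chi_\Lambda f(\cdot/n)).
\]
Set~$Y_\Lambda:=\E[F_\Lambda\,|\,\mathcal F_\Lambda]$ and~$Q_\Lambda:=F_\Lambda-Y_\Lambda$. The graph~$\mathsf G_\Lambda$ can be read from the dimers inside~$\Lambda$, so~$F_\Lambda$,~$Y_\Lambda$ and~$Q_\Lambda$ are functions of these dimers. In particular, they are~$\mathcal F_{\Lambda'}$-measurable for~$\Lambda'\ne\Lambda$. It follows that the~$Q_\Lambda$ are orthogonal and that~$\E[FQ_\Lambda]=\|Q_\Lambda\|_2^2$. Therefore,
\begin{equation}\label{eq:pyth}
\Bigl\|\sum_\Lambda Y_\Lambda\Bigr\|_2^2\ =\ \Bigl(\Var F-\sum_\Lambda\Var F_\Lambda\Bigr)+\sum_\Lambda\|Y_\Lambda\|_2^2.
\end{equation}
The last sum is~$O(n^2L^{-\delta_1/2})$ by Proposition~\ref{prop:box}.

To bound the bracket, apply Proposition~\ref{prop:columns} to~$\sum_\Lambda\pm F_\Lambda$, first with all signs positive and then with independent random signs over which we average. With the superscript~$i$ denoting the contribution of one column, this gives
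\[
\Var F-\sum_\Lambda\Var F_\Lambda\ =\ \sum_i\sum_{\Lambda\ne\Lambda'}\Cov(F^i_\Lambda,F^i_{\Lambda'})+O(n^2L^{-2}\log n).
\]
The supports of~$\chi_\Lambda$ and~$\chi_{\Lambda'}$ are more than~$2L$ apart. By~\eqref{eq:cov} and Proposition~\ref{prop:local}(2), each column contributes~$O(nL^{-1/2})$. So~\eqref{eq:pyth} is~$O(n^{2-2\delta})$ for some~$\delta>0$.

It remains to treat the~$Q_\Lambda$. We have~$|Q_\Lambda|\lesssim L^2$, and~$Q_\Lambda$ has mean zero given~$\mathsf G_\Lambda$. By the spectral gap bound, there is a function~$u_\Lambda$ of the dimers inside~$\Lambda$ such that
\[
Q_\Lambda=\sum_x(1-\Pi_x)u_\Lambda,\qquad\|u_\Lambda\|_2\lesssim L^{2+2C_0},
\]
where~$x$ runs over the faces whose four sides are in~$\Lambda$. Split this sum into the part~$D_\Lambda$ with~$x\in\cC_n$ and the part~$\widehat D_\Lambda$ with~$x\in\cC_{n-1}$. Each~$D_\Lambda$ is a function of the dimers inside~$\Lambda$ and has mean zero given~$\mathcal F_\Lambda$. So the~$D_\Lambda$ are orthogonal, and~$\|\sum_\Lambda D_\Lambda\|_2\lesssim(n/L)\,L^{4+2C_0}$. The same holds for the~$\widehat D_\Lambda$. It suffices to choose~$L$ so that~$8L\le n^{\delta_0}$ and~$L^{3+2C_0}\le n^{1/4}$.
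\end{proof}

\section{The limit of the height functions and the Aztec conformal structure}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let~$f$ be supported in~$\mathcal K$, with~$\|f\|_{C^2}\le1$. By Proposition~\ref{prop:mart}, the variables~$D_k$ of Proposition~\ref{prop:decomp} are martingale differences, and the~$\widehat D_k$ are backward martingale differences. So each of the two families is orthogonal. Summing the identity of Proposition~\ref{prop:increment} over~$n<k\le n'$, we get
\begin{equation}\label{eq:cauchyX}
\|X_{n'}(f)-X_n(f)\|_2\ \lesssim\ \Bigl(\sum_{k>n}k^{-4}k^{5/2}\Bigr)^{1/2}+\sum_{k>n}\bigl(k^{-1-\delta}+k^{-3/2}\bigr)\ \lesssim\ n^{-\delta}.
\end{equation}
Hence~$X_n(f)$ converges in~$L^2$, at the rate~$n^{-\delta}$, to a limit~$\Gamma(f)$ that is linear in~$f$. In particular,~$\|X_n(f)\|_2\lesssim1$. Also, Proposition~\ref{prop:columns} with~$L=n$ and~\eqref{eq:column} give~$\|J_n(f(\cdot/n))\|_2\lesssim n$, and so
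\begin{equation}\label{eq:step}
\|X_n(f)-X_{n-1}(f)\|_2\ \lesssim\ n^{-1}.
\end{equation}

Since~$h_n=h_{n-1}$ on~$\cC_{n-1}$, we have~$\langle h_n,f\rangle=\frac12X_n(f)+\frac12X_{n-1}(f_n)$, where~$f_n(v):=(1-\frac1n)^2f((1-\frac1n)v)$. Note that~$\|f_n-f\|_{C^2}\lesssim\|f\|_{C^3}/n$. Applying the above bounds to a slightly larger compact set, we find
\begin{equation}\label{eq:hX}
\|\langle h_n,f\rangle-X_n(f)\|_2\ \lesssim\ n^{-1}\|f\|_{C^3}.
\end{equation}
This proves the~$L^2$ estimate. By the convergence in law~\cite{BG,CJY}, each~$\Gamma(f)$ is a centered Gaussian variable with variance~$\iint f\mathcal Gf$. By linearity,~$\Gamma$ is the GFF.

For the almost sure convergence, fix~$\chi\in C_c^\infty(\Dd)$ and consider the Hilbert norm
\[
\|T\|_\chi^2:=\sum_{l\in\Z^2}(1+|l|)^{-10}\,\bigl|T(\chi e^{i\pi l\cdot v})\bigr|^2 .
\]
The test functions here have~$C^3$ norm~$O((1+|l|)^3)$. So~\eqref{eq:cauchyX}--\eqref{eq:hX} remain true for the~$L^2$ norms of the corresponding quantities~$\|\cdot\|_\chi$. Let~$n_k:=\lfloor k^{1/\delta}\rfloor$. By~\eqref{eq:cauchyX} and~\eqref{eq:step}, both
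\[
\|X_{n_k}-\Gamma\|_\chi\qquad\text{and}\qquad\sum_{n_k<n\le n_{k+1}}\|X_n-X_{n-1}\|_\chi
\]
have~$L^2$ norm~$O(1/k)$. Their squares are almost surely summable, so~$\|X_n-\Gamma\|_\chi\to0$ almost surely. By~\eqref{eq:hX} and the same argument,~$\|\langle h_n,\cdot\rangle-X_n\|_\chi\to0$ almost surely. This gives the convergence for all test functions supported in~$\{\chi=1\}$. We conclude by taking a sequence of functions~$\chi$ for which these sets exhaust~$\Dd$.
\end{proof}

The conformal coordinate~$\zeta$ enters the next proof in the same way as in~\cite{CR}. Let~$\square:=\partial_\tau^2-\frac12\Delta_x$. For a smooth function~$u$ on~$\Dd$, a direct computation gives
\begin{equation}\label{eq:selfsimilar}
\square\,[u(x/\tau)]\ =\ -\frac1{2\tau^2}\Bigl[(1-2r^2)\partial_r^2+\Bigl(\frac1r-4r\Bigr)\partial_r+\frac1{r^2}\partial_\phi^2\Bigr]u\ =\ -\frac{\rho^2}{2\tau^2r^2}\,\Delta_\zeta u.
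\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:coins}]
Multiply~\eqref{eq:wave} by~$\psi(x/N,(n+1)/N)$, sum over~$n$ and~$x\in\cC_{n+1}$, and move the wave operator to~$\psi$. With~$\Xi_N:=\sum_{n,x}\psi(x/N,n/N)\xi_n(x)$, we obtain
\[
\Xi_N+\sum_{n,x}\psi\Bigl(\frac xN,\frac{n+1}N\Bigr)\widehat\xi_n(x)\ =\ \sum_n\frac{n^2}{2N^2}\,X_n(g_{n,N})+O(N^{-1/2})\quad\text{in~$L^2$,}
\]
where~$g_{n,N}(v):=(\square\psi)(nv/N,(n+1)/N)$. The error comes from~$O(N^3)$ terms of size~$N^{-4}\sqrt N$.

The variable~$\Gamma(f)$ is a function of~$M_{n+1},M_{n+2},\dots$ for every~$n$. By Proposition~\ref{prop:mart}(2), it is orthogonal to all the~$\widehat\xi_n(x)$. Let~$u(v):=\int\mathcal G(v,v')f(v')\,dv'$. By~\eqref{eq:cauchyX},~$\E[\Gamma(f)X_n(g_{n,N})]=\int g_{n,N}\,u+o(1)$, uniformly over the relevant~$n\asymp N$. Hence
\[
\frac2N\,\E[\Gamma(f)\,\Xi_N]\ \to\ \iint(\square\psi)(x,\tau)\,u(x/\tau)\,dx\,d\tau\ =\ \iint\psi\;\square[u(x/\tau)]\,dx\,d\tau.
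\]
By~\eqref{eq:GFF},~$-\Delta_\zeta u=\frac1\pi f\cdot\frac r\rho\frac{dr}{d\rho}$. Moreover,~$\frac\rho r\frac{dr}{d\rho}=\frac{1-\rho^2}{1+\rho^2}=\sqrt{1-2r^2}$. So~\eqref{eq:selfsimilar} gives~$\square[u(x/\tau)]=f\sqrt{1-2r^2}/(2\pi\tau^2)$, which is the first claim.

Now take~$\psi(x,\tau)=\omega(\tau)f(x/\tau)$, where~$\omega\ge0$ is smooth, non-zero and supported in~$(1,2)$. If~$f\ne0$, the limit is positive, so~$\E[\Gamma(f)\Xi_N]\ge c_fN$ for large~$N$. The variables~$\xi_n(x)$ are bounded and orthogonal, hence~$\|\Xi_N\|_2=O(N^{3/2})$. Also~$\E[\Xi_N\,|\,M_N]=0$. The second claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Conclusion}
We have shown that the domino shuffling does not resample the macroscopic fluctuations of the Aztec diamond. It produces one Gaussian Free Field and transports it along the rays of the light cone, so that the random height function becomes self-similar, as the t-embeddings of~\cite{CR} do. The wave equation that governs these embeddings also determines the response of the limiting field to the coins.

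Several questions remain. The first is to find the sharp rate of convergence; see Remark~\ref{rem:missing}. The second is whether~$\Gamma$ generates the whole tail~$\sigma$-field of the shuffling. Finally, it would be interesting to treat doubly periodic weights, for which the fluctuations contain an additional discrete component coming from the gaseous bubbles, and to understand how this component evolves in time.

\begin{thebibliography}{99}

\bibitem{BNR} T.~Berggren, M.~Nicoletti, and M.~Russkikh. Perfect t-embeddings of uniformly weighted Aztec diamonds and tower graphs. \emph{Int. Math. Res. Not. IMRN}, (7):5963--6007, 2024.

\bibitem{BCF} A.~Borodin, I.~Corwin, and P.~L. Ferrari. Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes. \emph{Probab. Theory Related Fields}, 172:245--321, 2018.

\bibitem{BF} A.~Borodin and P.~L. Ferrari. Anisotropic growth of random surfaces in $2+1$ dimensions. \emph{Comm. Math. Phys.}, 325:603--684, 2014.

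\bibitem{BR} T.~Brox and H.~Rost. Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities. \emph{Ann. Probab.}, 12:742--759, 1984.

\bibitem{BG} A.~Bufetov and V.~Gorin. Fluctuations of particle systems determined by Schur generating functions. \emph{Adv. Math.}, 338:702--781, 2018.

\bibitem{CET} G.~Cannizzaro, D.~Erhard, and F.~Toninelli. The stationary AKPZ equation: logarithmic superdiffusivity. \emph{Comm. Pure Appl. Math.}, 76:3044--3103, 2023.

\bibitem{CLR2} D.~Chelkak, B.~Laslier, and M.~Russkikh. Bipartite dimer model: perfect t-embeddings and Lorentz-minimal surfaces. arXiv:2109.06272, 2021.

\bibitem{CLR1} D.~Chelkak, B.~Laslier, and M.~Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. \emph{Proc. Lond. Math. Soc. (3)}, 126:1656--1739, 2023.

\bibitem{CR} D.~Chelkak and S.~Ramassamy. Fluctuations in the Aztec diamonds via a space-like maximal surface in Minkowski 3-space. arXiv:2002.07540, 2020.

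\bibitem{CJY} S.~Chhita, K.~Johansson, and B.~Young. Asymptotic domino statistics in the Aztec diamond. \emph{Ann. Appl. Probab.}, 25:1232--1278, 2015.

\bibitem{CT} S.~Chhita and F.~Toninelli. The domino shuffling algorithm and anisotropic KPZ stochastic growth. \emph{Ann. H. Lebesgue}, 4:1005--1034, 2021.

\bibitem{CEP} H.~Cohn, N.~Elkies, and J.~Propp. Local statistics for random domino tilings of the Aztec diamond. \emph{Duke Math. J.}, 85:117--166, 1996.

\bibitem{EKLP} N.~Elkies, G.~Kuperberg, M.~Larsen, and J.~Propp. Alternating-sign matrices and domino tilings.~II. \emph{J. Algebraic Combin.}, 1:219--234, 1992.

\bibitem{FF} P.~L. Ferrari and R.~Frings. On the partial connection between random matrices and interacting particle systems. \emph{J. Stat. Phys.}, 141:613--637, 2010.

\bibitem{Huang} J.~Huang. Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789, 2026.

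\bibitem{JPS} W.~Jockusch, J.~Propp, and P.~Shor. Random domino tilings and the arctic circle theorem. arXiv:math/9801068, 1998.

\bibitem{Joh02} K.~Johansson. Non-intersecting paths, random tilings and random matrices. \emph{Probab. Theory Related Fields}, 123:225--280, 2002.

\bibitem{Joh05} K.~Johansson. The arctic circle boundary and the Airy process. \emph{Ann. Probab.}, 33:1--30, 2005.

\bibitem{Kenyon} R.~Kenyon. Local statistics of lattice dimers. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 33:591--618, 1997.

\bibitem{KOS} R.~Kenyon, A.~Okounkov, and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math. (2)}, 163:1019--1056, 2006.

\bibitem{Lenard} A.~Lenard. Momentum distribution in the ground state of the one-dimensional system of impenetrable bosons. \emph{J. Math. Phys.}, 5:930--943, 1964.

\bibitem{LRS} M.~Luby, D.~Randall, and A.~Sinclair. Markov chain algorithms for planar lattice structures. \emph{SIAM J. Comput.}, 31:167--192, 2001.

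\bibitem{LZ} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque}, 157--158:249--271, 1988.

\bibitem{Nordenstam} E.~Nordenstam. On the shuffling algorithm for domino tilings. \emph{Electron. J. Probab.}, 15:75--95, 2010.

\bibitem{Propp} J.~Propp. Generalized domino-shuffling. \emph{Theoret. Comput. Sci.}, 303:267--301, 2003.

\bibitem{RT} D.~Randall and P.~Tetali. Analyzing Glauber dynamics by comparison of Markov chains. \emph{J. Math. Phys.}, 41:1598--1615, 2000.

\bibitem{Toninelli} F.~Toninelli. A $(2+1)$-dimensional growth process with explicit stationary measures. \emph{Ann. Probab.}, 45:2899--2940, 2017.

\bibitem{Zhang} X.~Zhang. Domino shuffling height process and its hydrodynamic limit. arXiv:1808.07409, 2018.

\end{thebibliography}
\end{document}
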